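\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Cen}{\mathbf{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\C}{\mathrm{C}}
\newcommand{\T}{{\mathsf T}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title[No local criterion for CCA groups]{There is no local criterion for a finite group to be CCA}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A group is \emph{CCA} if every colour-preserving automorphism of each of its connected Cayley graphs is affine. Among simple groups, this property is decided by the orders of single elements. We show that the situation for general groups is as far from this as it can be. For some $c>0$ and infinitely many $n$, there are a CCA group and a non-CCA group of order $n$ that no first-order sentence with counting quantifiers and $c\log n$ variables can distinguish. In particular, the Weisfeiler--Leman dimension of a group of order $n$ can have order of magnitude $\log n$. We also show that, under the Exponential Time Hypothesis, recognising CCA groups from their multiplication tables cannot be done in time $n^{o(\log n)}$. Both results are optimal.
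\end{abstract}

\maketitle

\section{Introduction}

Throughout, groups and graphs are finite and logarithms have base $2$. Given a generating set $S$ of a group $G$, the \emph{Cayley graph} $\Cay(G,S)$ has the elements of $G$ as vertices, and joins $x$ to $xs$ by an edge of colour $\{s,s^{-1}\}$ whenever $s\in S$. Its group $\Aut_c(\Cay(G,S))$ of colour-preserving automorphisms consists of the permutations $\varphi$ of $G$ such that
$$\varphi(xs)\in\{\varphi(x)s,\ \varphi(x)s^{-1}\}\qquad\text{for all $x\in G$ and $s\in S$}.$$
This group contains the group $G_L$ of left translations. The normaliser of $G_L$ in it is $G_L\rtimes\Aut_{\pm1}(G,S)$, where $\Aut_{\pm1}(G,S)$ is the group of automorphisms of $G$ that fix or invert each element of $S$. The elements of this normaliser are called \emph{affine}.

\begin{defn}[\cite{HKMM}]
A group $G$ is \emph{CCA} if, for every generating set $S$ of $G$, all elements of $\Aut_c(\Cay(G,S))$ are affine.
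\end{defn}

The CCA problem asks which groups are CCA. Hujdurovi\'c, Kutnar, D.~W.~Morris and J.~Morris \cite{HKMM} solved it for abelian and generalised dihedral groups. It has since been solved for groups of odd square-free order \cite{DHKM}, and more generally for Sylow cyclic groups of order not divisible by four \cite{MMV1}. Fuller and Morris \cite{FM} found new non-CCA families, starting from a computer search. For recent related work, see \cite{AM,DWM}. The result closest to ours is the theorem of Morgan, Morris and Verret \cite{MMV2} that the CCA simple groups are exactly those without elements of order four. The same paper constructs many non-CCA $2$-groups, but does not decide which $2$-groups are CCA.

One would like a criterion of this kind for all groups. We prove that there is none, even for $2$-groups and even if the criterion may involve a great many elements at a time. A \emph{$k$-variable sentence} is a statement built from equations between group words, using Boolean connectives and the quantifiers ``there are at least $j$ elements $x$ such that''. At most $k$ different variables may appear, but they may be reused and there is no bound on the length. The criterion of \cite{MMV2} is a $1$-variable sentence.

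\begin{thm}\label{thm:local}
There is a constant $C$ such that, for every $k\geq1$, there exist a CCA $2$-group and a non-CCA $2$-group, of the same order at most $2^{Ck}$, that satisfy exactly the same $k$-variable sentences.
\end{thm}

For instance, the two groups have equally many $k$-generator subgroups of each isomorphism type. The theorem is optimal apart from the value of $C$: a group of order $n$ has a generating set of size at most $\log n$, and so is determined up to isomorphism by a sentence with at most $1+\log n$ variables.

Brachter and Schweitzer \cite{BS} introduced the Weisfeiler--Leman dimension of a group in connection with the group isomorphism problem, and asked whether it is bounded. Up to a constant factor, it is the least $k$ such that $k$-variable sentences determine the group. As the two groups in Theorem~\ref{thm:local} are not isomorphic, we obtain a sharp negative answer.

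\begin{cor}
The largest Weisfeiler--Leman dimension of a group of order at most $n$ is $\Theta(\log n)$.
\end{cor}

Theorem~\ref{thm:local} does not exclude criteria that refer to automorphisms or to arbitrary subsets. Our second theorem says that, under a standard hypothesis, no criterion of any kind is substantially easier to check than the definition. The \emph{Exponential Time Hypothesis} (ETH) asserts that, for some $\varepsilon>0$, $3$-SAT with $N$ variables cannot be solved in time $O(2^{\varepsilon N})$.

\begin{thm}\label{thm:hard}
Whether a group of order $n$ is CCA can be decided from its multiplication table in time $n^{\log n+O(1)}$. If ETH holds, then this cannot be done in time $n^{o(\log n)}$, even for $2$-groups.
\end{thm}

Section~\ref{prelim} contains two lemmas on non-CCA $2$-groups. In Section~\ref{sec:flips}, we attach to a $2$-group $P$ a group whose CCA property is governed by the automorphisms of $P$ that fix or invert each member of a generating set. Suitable choices of $P$ then give Theorem~\ref{thm:local} in Section~\ref{sec:local} and Theorem~\ref{thm:hard} in Section~\ref{sec:hard}. The classification of finite simple groups is not used.

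\section{Preliminaries}\label{prelim}

We write $[x,y]=xyx^{-1}y^{-1}$. The derived subgroup, centre and Frattini subgroup of a group $P$ are denoted by $P'$, $\Cen(P)$ and $\Phi(P)$. We use one known fact about colour-preserving automorphisms: if $S$ generates $G$, then the vertex-stabilisers in $\Aut_c(\Cay(G,S))$ are $2$-groups \cite[Lemma~6.3]{HKMM}.

\begin{lem}\label{lem:quadratic}
Let $G$ be a non-CCA $2$-group. Then there are a minimal generating set $S$ of $G$, an element $\varphi\in\Aut_c(\Cay(G,S))$ fixing $1$, and a non-trivial homomorphism $x\mapsto\alpha_x$ from $G$ to $\Aut_{\pm1}(G,S)$, such that
\begin{equation}\label{eq:quadratic}
\varphi(xy)=\varphi(x)\,\alpha_x(\varphi(y))\qquad\text{for all $x,y\in G$}.
\end{equation}
\end{lem}
\begin{proof}
Choose a generating set $S$ such that $A=\Aut_c(\Cay(G,S))$ has a non-affine element. Shrinking $S$ can only enlarge $A$, so we may take $S$ minimal. Now $A$ is a $2$-group and $N=G_L\rtimes\Aut_{\pm1}(G,S)$ is a proper subgroup, so some $\varphi\in A\setminus N$ normalises $N$. After multiplying by a translation, we have $\varphi(1)=1$.

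Let $L_x$ be left translation by $x$. Then $\varphi L_x\varphi^{-1}$ lies in $N$ and maps $1$ to $\varphi(x)$, so it equals $L_{\varphi(x)}\alpha_x$ for some $\alpha_x\in\Aut_{\pm1}(G,S)$. The map $x\mapsto\alpha_x$ is a homomorphism, and it is non-trivial because $\varphi$ does not normalise $G_L$. Evaluating at $\varphi(y)$ gives \eqref{eq:quadratic}.
\end{proof}

\begin{lem}\label{lem:order}
In the situation of Lemma~\ref{lem:quadratic}, let $s,t\in S$ with $\alpha_t(s)\neq s$, and let $u$ be an even power of $s$. If $[t,u]$ is central in $G$, then $u^4=1$.
\end{lem}
\begin{proof}
Since $\Aut_{\pm1}(G,S)$ is an elementary abelian $2$-group, $\alpha_x=1$ for every conjugate $x$ of $u$. As $\varphi$ preserves each monochromatic cycle through $1$, there is a sign $\varepsilon$ with $\varphi(s^i)=s^{\varepsilon i}$ for all $i$, and $\varphi$ permutes $\{t,t^{-1}\}$. For $g=t^{\pm1}$, two applications of \eqref{eq:quadratic} give
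$$\varphi(gug^{-1})\varphi(g)=\varphi(gu)=\varphi(g)u^{-\varepsilon}.$$
Put $z=[t,u]$, so that $tut^{-1}=zu$ and $t^{-1}ut=z^{-1}u$. By the last display, $\varphi(zu)$ and $\varphi(z^{-1}u)$ are $(zu)^{-\varepsilon}$ and $(z^{-1}u)^{-\varepsilon}$ in some order. Hence $u^{2\varepsilon}=\varphi(u^2)=\varphi(zu)\varphi(z^{-1}u)=u^{-2\varepsilon}$.
\end{proof}

\section{Flips and the CCA property}\label{sec:flips}

\begin{defn}
A \emph{marked group} is a group $P$ of exponent dividing $8$, together with an epimorphism $\psi\colon P\to B=(\ZZ/\nu\ZZ)^d$, where $\nu\in\{2,4\}$ and $P/P'$ has exponent dividing $\nu$. We write $K=\ker\psi$.
\begin{enumerate}[(i)]
\item A \emph{flip} is an automorphism $\alpha\neq1$ of $P$ such that $P$ is generated by the elements fixed by $\alpha$ together with the elements of $K$ inverted by $\alpha$.
\item A \emph{weak flip} consists of homomorphisms $\eta\colon P\to P/\Cen(P)$ and $\eta'\colon P'\to P'$ and a generating set $X_+\cup X_-$ of $P$, such that
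\begin{itemize}
\item $\eta'([x,y])=[\eta(x),\eta(y)]$ for all $x,y\in P$;
\item $\eta(x)=x\Cen(P)$ for $x\in X_+$, and $\eta(x)=x^{-1}\Cen(P)$ for $x\in X_-$;
\item $X_-$ is a non-empty subset of $K\Phi(P)\setminus\Phi(P)$.
\end{itemize}
Here the commutator of two cosets of $\Cen(P)$ means the commutator of any representatives.
\end{enumerate}
\end{defn}

We now attach a group $G(P)$ to a marked group $P$. Let
$$W=P\wr\C_2=(P\times P)\rtimes\langle\tau\rangle,$$
a group of exponent dividing $16$. Let $\Lambda=(\ZZ/2^{10}\ZZ)^d$, with standard generators $a_1,\dots,a_d$, and let
$$Y=(\Lambda\times\Lambda)\rtimes\langle\omega\rangle,$$
where $\omega$ has order $2^{10}$ and acts as the map $J\colon(a,a')\mapsto(2a-a',a)$. Since $(J-1)^2=0$, we have $J^j=1+j(J-1)$. Thus $Y$ is well defined and has nilpotency class at most $2$.

Choose $x_1,\dots,x_d\in P$ that $\psi$ maps to the standard generators of $B$. In $W\times Y$, put $g_i=((x_i,1),(a_i,0))$ and $f=(\tau,\omega)$, and define
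$$G(P)=\langle K\times K,\ g_1,\dots,g_d,\ f\rangle .$$
This is the full preimage of a subgroup of $(B\wr\C_2)\times Y$ that depends only on $B$. In particular, it does not depend on the choice of the $x_i$. It is a $2$-group of order at most $2^{11}|P|^{22}$.

Write $x\mapsto\bar x$ for the natural map from $P$ to $E=P/\Phi(P)$, and write $E$ additively.

\begin{lem}\label{lem:frattini}
The map $\chi\colon G(P)\to E\oplus\FF_2$ that sends $((x,x')\tau^j,y)$ to $(\bar x+\bar x',j)$ is an epimorphism with kernel $\Phi(G(P))$.
\end{lem}
\begin{proof}
Clearly $\chi$ is an epimorphism. Let $r=\dim E$. Since $B$ is a free $\ZZ/\nu\ZZ$-module, $P/P'\cong K/P'\times B$. Hence $K=P'\langle x_{d+1},\dots,x_r\rangle$ for some $x_{d+1},\dots,x_r$. Put $g_i=((x_i,1),1)$ for $i>d$. The derived subgroup of $\langle g_1,\dots,g_r\rangle$ is $P'\times1$, so $\langle g_1,\dots,g_r,f\rangle$ contains $K\times K$. Thus $G(P)$ is generated by $r+1$ elements, and the result follows.
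\end{proof}

Part (1) of the next proposition adapts the wreath product construction of \cite{HKMM,MMV1}. The factor $Y$ is what makes the partial converse (2) true.

\begin{prop}\label{prop:transfer}
Let $P$ be a marked group.
\begin{enumerate}
\item If $P$ has a flip, then $G(P)$ is non-CCA.
\item If $G(P)$ is non-CCA, then $P$ has a weak flip.
\end{enumerate}
\end{prop}
\begin{proof}
Write $G=G(P)$.

(1) Let $\alpha$ be a flip. Then $\psi\alpha=\psi$, and the fixed subgroup of $\alpha$ maps onto $B$, so we may assume that $\alpha$ fixes $x_1,\dots,x_d$. Let $S$ consist of $f,g_1,\dots,g_d$ and all $((x,1),1)$ with $x\in K$ and $\alpha(x)=x^{\pm1}$. By Lemma~\ref{lem:frattini}, $S$ generates $G$. Define
$$\varphi\big((x,x')\tau^j,y\big)=\big((\alpha(x),x')\tau^j,y\big).$$
This is a permutation of $G$, because $\psi\alpha=\psi$. For $g\in G$ and $s\in S$ we have $\varphi(gs)=\varphi(g)s$, except when the exponent of $\tau$ in $g$ is even and $s=((x,1),1)$ with $\alpha(x)\neq x$. In that case, $\varphi(gs)=\varphi(g)s^{-1}$. So $\varphi$ preserves colours. There is an $s$ of the latter kind, and for it $\varphi(fs)=fs\neq fs^{-1}=\varphi(f)\varphi(s)$. As $\varphi(1)=1$, this shows that $\varphi$ is not affine.

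(2) Take $S$ and $x\mapsto\alpha_x$ as in Lemma~\ref{lem:quadratic}, and choose $t\in S$ with $\alpha:=\alpha_t\neq1$. Let $S_-$ be the non-empty set of elements of $S$ that $\alpha$ does not fix. Let $\pi\colon G\to W$ be the projection and put $\theta=\pi\alpha$. Let $N$ be the kernel of the natural map $G\to\langle\omega\rangle$. Then $G=N\langle f\rangle$ and $N\leq(P\times P)\times(\Lambda\times\Lambda)$.

Modulo $2$, the map $J$ interchanges the two coordinates. So both $W$ and $Y$ map naturally onto $\FF_2^d\wr\C_2$, and the two resulting homomorphisms on $G$ agree on the defining generators. Therefore
\begin{equation}\label{eq:mod2}
\psi(x)\equiv a\quad\text{and}\quad\psi(x')\equiv a'\pmod 2\qquad\text{for all $((x,x'),(a,a'))\in N$}.
\end{equation}

Let $s\in S_-$. Write $s=n_sf^j$ with $n_s=((x_s,x'_s),\mathbf a)\in N$. Since $s^{16}\in1\times Y$ and $Y$ has class at most $2$, Lemma~\ref{lem:order} gives $s^{64}=1$. Hence $16$ divides $j$, and
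$$0=\sum_{i=0}^{63}J^{ij}\mathbf a=64\,\mathbf a+2016\,j(J-1)\mathbf a .$$
Reducing modulo $128$ shows that $\mathbf a\equiv0\pmod2$. By \eqref{eq:mod2}, both $x_s$ and $x'_s$ lie in $K\Phi(P)$. They do not both lie in $\Phi(P)$, by Lemma~\ref{lem:frattini} and the minimality of $S$. Moreover $\theta(f^j)=\pi(f^j)=1$, because $W$ has exponent dividing $16$. It follows that $\pi(n_s)=\pi(s)$ and $\theta(n_s)=\pi(n_s)^{-1}$.

In particular, $\theta$ and $\pi$ agree modulo $\Phi(P)\times\Phi(P)$ on $S$, and hence on $G$. Thus both map $N$ into $P\times P$. Let $\theta_1,\pi_1,\pi_2\colon N\to P$ be the corresponding coordinate maps, and put $N_1=\ker\pi_2$ and $N_2=\ker\pi_1$. These two subgroups commute. We have $\pi_1(N_1)=P$, and $\theta_1$ agrees with $\pi_1$ modulo $\Phi(P)$, so $\theta_1(N_1)=P$. Consequently $\theta_1(N_2)\leq\Cen(P)$, and the rule
$$\eta(\pi_1(n))=\theta_1(n)\Cen(P)\qquad(n\in N)$$
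defines a homomorphism $\eta\colon P\to P/\Cen(P)$. The derived subgroup of $N_1$ is $P'\times1$. Let $\eta'\colon P'\to P'$ be the restriction of $\theta_1$ to it. Lifting $x,y\in P$ to $N_1$, we see that $\eta'([x,y])=[\eta(x),\eta(y)]$.

It remains to find $X_+$ and $X_-$. Some $h\in S$ maps to an odd power of $\omega$. Then $h\notin S_-$ and $G=N\langle h\rangle$. Write each $s\in S\setminus S_-$ as $n_sh^i$ with $n_s\in N$. Then $\alpha$ fixes $n_s$, so $\theta(n_s)=\pi(n_s)$; again we write $\pi(n_s)=(x_s,x_s')$. For every $s\in S$, put $y_s=\pi_1(hn_sh^{-1})$, which is a conjugate of $x_s'$. Since $\theta(h)=\pi(h)$, the map $\eta$ inverts both $x_s$ and $y_s$ modulo $\Cen(P)$ if $s\in S_-$, and fixes both modulo $\Cen(P)$ otherwise.

The vectors $\chi(n_s)=(\bar x_s+\bar y_s,0)$ and $\chi(h)$ span $E\oplus\FF_2$, so the elements $x_s$ and $y_s$ generate $P$. We may therefore take
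\[X_+=\{x_s,y_s\mid s\in S\setminus S_-\}\quad\text{and}\quad X_-=\{x_s,y_s\mid s\in S_-\}\setminus\Phi(P).\qedhere\]
\end{proof}

\section{The CCA property is not local}\label{sec:local}

We construct a split extension $P_0$, which has a flip, and a twisted version $P_1$, which has no weak flip. The twist is detected by a trace, but it can be undone over every subgroup of $B$ with few generators. This is a linear-algebraic analogue of the graphs of Cai, F\"urer and Immerman \cite{CFI}, with a dimension expander (see \cite{LZ}) in place of an expander graph.

\subsection{The two groups}
The following lemma is a routine counting argument.

\begin{lem}\label{lem:expander}
For all sufficiently large $m$, there are $m\times m$ matrices $A_1=I,A_2,\dots,A_9$ over $\FF_2$ such that
\begin{enumerate}[(i)]
\item $\dim\sum_iA_iM\geq2\dim M$ for every subspace $M$ of $\FF_2^m$ with $\dim M\leq m/4$;
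\item $A_\zeta:=\sum_i\zeta_iA_i$ has rank greater than $m/2$ for every non-zero $\zeta\in\FF_2^9$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose $A_2,\dots,A_9$ independently and uniformly at random. If (i) fails for some $M$ of dimension $j\geq1$, then all the $A_iM$ lie in a subspace $M'$ of dimension $2j$. There are at most $2^{3jm}$ pairs $(M,M')$, and for each of them this has probability at most $2^{-8j(m-2j)}\leq2^{-4jm}$. So (i) fails with probability $O(2^{-m})$.

For $\zeta\neq0$, the matrix $A_\zeta$ is either $I$ or uniformly random. In the latter case, the expected size of its kernel is less than $2$. So (ii) fails with probability $O(2^{-m/2})$.
\end{proof}

Let $R=\ZZ/4\ZZ$, and lift the $A_i$ to matrices over $R$, keeping $A_1=I$. Put
$$U_1=\Big\{u\in(R^m)^9\ \Big|\ \sum_iA_i^\T u_i=0\Big\},\qquad U_2=\Big\{v\in(R^m)^9\ \Big|\ \sum_iA_iv_i=0\Big\}.$$
As $A_1=I$, these are free direct summands of $(R^m)^9$, in which the last eight components are arbitrary. For $u\in(R^m)^9$ and $x\in R^m$, write $u(x)=(u_i^\T x)_i\in R^9$. For a $9$-tuple $b$ of $m\times m$ matrices, write $b(x,y)=(x^\T b_iy)_i\in R^9$. Fix such a tuple $c$ with $\tr c_1=1$ and $c_2=\dots=c_9=0$.

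For $\delta\in\{0,1\}$, let $P_\delta$ be the set $R^m\times R^m\times U_1\times U_2\times R^9$ with the product
\begin{multline*}
(x,y,u,v,z)(x',y',u',v',z')\\=\big(x+x',\ y+y',\ u+u',\ v+v',\ z+z'+u'(x)+v'(y)+\delta c(x,y')\big).
\end{multline*}
This is a group of order $4^{18m+9}$, class $2$ and exponent dividing $8$. Let $\psi\colon P_\delta\to B=R^m\oplus R^m$ be the projection to $(x,y)$, and let $Z=R^9$ be the last factor. The commutator of the two elements above is
\begin{equation}\label{eq:comm}
u'(x)-u(x')+v'(y)-v(y')+\delta c(x,y')-\delta c(x',y)\in Z.
\end{equation}

\begin{lem}\label{lem:twogroups}
Both $P_0$ and $P_1$ are marked groups. The group $P_0$ has a flip, and $P_1$ has no weak flip.
\end{lem}
\begin{proof}
Bars denote reduction modulo $2$. Suppose that $\xi\in\FF_2^9$ is orthogonal to $v(y)$ for all $v\in\bar U_2$ and all $y$. Then $\xi_iI=\xi_1A_i$ for all $i\geq2$, so $\xi=0$ by Lemma~\ref{lem:expander}(ii). Hence the values $v(y)$ span $Z$, and $P_\delta'=Z$. So $M=P_\delta/P_\delta'$ is a free $R$-module and $P_\delta$ is marked.

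Let $\beta\colon\bar M\times\bar M\to\bar Z$ be the reduction of \eqref{eq:comm}. If $(x,y,u,v)$ is in its radical, then varying $u'$ and $v'$ gives $x=y=0$, and varying $x'$ and $y'$ then gives $u=v=0$. Thus $\beta$ has trivial radical, and so $\Cen(P_\delta)=Z$.

The map $(x,y,u,v,z)\mapsto(x,y,-u,-v,-z)$ is a flip of $P_0$.

Suppose that $P_1$ has a weak flip. Then $\eta$ induces an endomorphism of $M$ that is congruent to the identity modulo $2$. Write it as $1+2\epsilon$, where $\epsilon$ is an endomorphism of $\bar M$. Now $\epsilon$ kills the image of $X_+$ and fixes the image of $X_-$. So $\epsilon$ is a non-zero idempotent whose image lies in $\bar U=\bar U_1\oplus\bar U_2$. The commutator condition shows that $\eta'=1+2\epsilon'$, where $\epsilon'$ is an endomorphism of $\bar Z$ such that
\begin{equation}\label{eq:idem}
\epsilon'\beta(w,w')=\beta(\epsilon w,w')+\beta(w,\epsilon w')\qquad\text{for all $w,w'\in\bar M$}.
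\end{equation}

Regard $(u,v)\in\bar U$ as the linear map $(x,y)\mapsto u(x)+v(y)$ from $\bar B$ to $\bar Z$. Since $\beta$ vanishes on $\bar U\times\bar U$, equation \eqref{eq:idem} gives $\epsilon w'=\epsilon'\circ w'$ for all $w'\in\bar U$. The values of these maps span $\bar Z$, so $\epsilon'$ is a non-zero idempotent. Also $\epsilon'\circ\bar U_2\subseteq\bar U_2$.

Now $\bar U_2$ is the kernel of the surjection $\bar Z\otimes\FF_2^m\to\FF_2^m$ given by $\zeta\otimes w\mapsto A_\zeta w$. As $\epsilon'\otimes1$ preserves this kernel, there is a matrix $Q$ with $A_{\epsilon'\zeta}=QA_\zeta$ for all $\zeta$. Suppose that $\epsilon'\neq1$, and choose non-zero $\zeta$ and $\zeta'$ with $\epsilon'\zeta=\zeta$ and $\epsilon'\zeta'=0$. Then $Q$ is the identity on $\im A_\zeta$ and zero on $\im A_{\zeta'}$, contrary to Lemma~\ref{lem:expander}(ii). Therefore $\epsilon'=1$.

By \eqref{eq:idem}, $\beta$ now vanishes on $\ker\epsilon\times\ker\epsilon$. Moreover, $\ker\epsilon$ projects onto $\bar B$. Write $\one_j$ for the $j$th standard basis vector, and choose elements $(\one_j,0,\,\cdot\,,v^{(j)})$ and $(0,\one_l,u^{(l)},\,\cdot\,)$ of $\ker\epsilon$ for all $j$ and $l$. Then
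$$u^{(l)}(\one_j)+v^{(j)}(\one_l)+c(\one_j,\one_l)=0.$$
Define a tuple $b$ of matrices over $\FF_2$ by $b(\one_j,\one_l)=v^{(j)}(\one_l)$. The conditions $v^{(j)}\in\bar U_2$ and $u^{(l)}\in\bar U_1$ become
$$\sum_iA_ib_i^\T=0\qquad\text{and}\qquad\sum_iA_i^\T(b_i+c_i)=0.$$
Adding the traces of these equations gives $\tr c_1=0$ in $\FF_2$, a contradiction.
\end{proof}

\subsection{Local isomorphisms}
For $F\leq B$, let $P_\delta(F)$ be the preimage of $F$ in $P_\delta$. The use of expansion in the next proof is modelled on width lower bounds in proof complexity \cite{BW}.

\begin{lem}\label{lem:localiso}
Let $\ell\leq m/512$, and call a subgroup of $B$ \emph{small} if it is generated by at most $\ell$ elements. To each small $F$ one can assign a non-empty set $\mathcal I(F)$ of isomorphisms $\iota\colon P_0(F)\to P_1(F)$ satisfying $\psi\iota=\psi$, with the following property: if $F\leq F'$ are small, then $\mathcal I(F)$ is exactly the set of restrictions to $P_0(F)$ of the members of $\mathcal I(F')$.
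\end{lem}
\begin{proof}
Let $M$ be a submodule of $R^m$ with $\log|M|\leq m/4$. Applying Lemma~\ref{lem:expander}(i) to $M\cap2R^m$ and to the image of $M$ in $R^m/2R^m$, we obtain
\begin{equation}\label{eq:expand}
\log\Big|\sum_iA_iM\Big|\geq2\log|M|.
\end{equation}
For an $m\times m$ matrix $C$ over $R$, put $\rho(C)=\log|\im C|$. Note that $\rho(C+C')\leq\rho(C)+\rho(C')$. For two such matrices, put
$$\partial(C,C')=(CA_i+A_iC')_{1\leq i\leq9}.$$

Let $F$ be small, and let $F_1,F_2\leq R^m$ be its two projections. Let $L(F)$ be the module of $9$-tuples $X$ in which each $X_i$ is the sum of a matrix with all columns in $F_1$ and a matrix with all rows in $F_2$. Then $\rho(X_i)\leq4\ell$ for $X\in L(F)$. Define
$$\mathcal E(F)=\{(C,C')\mid \partial(C,C')\in L(F)\text{ and }\rho(C)\leq m/8\}.$$
We claim that $\mathcal E(F)$ is a module on which $\partial$ is injective. Suppose that $X=\partial(C,C')\in L(F)$ and $\rho(C)\leq m/4$. Since $A_1=I$, we have $C'=X_1-C$, and so $A_iC=CA_i+A_iX_1-X_i$. Applying \eqref{eq:expand} to $\im C$ gives
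$$\rho(C)\leq\sum_{i=2}^9\rho(A_iX_1-X_i)\leq64\ell\leq m/8.$$
Hence $\mathcal E(F)$ is closed under addition. If $X=0$, the first inequality gives $C=0$, and then $C'=0$. This proves the claim.

For $9$-tuples of matrices, put $\langle X,b\rangle=\sum_i\tr(X_ib_i^\T)$. Call $b$ \emph{good for $F$} if
\begin{equation}\label{eq:good}
\langle\partial(C,C'),b\rangle=\tr(C'c_1^\T)\qquad\text{for all $(C,C')\in\mathcal E(F)$}.
\end{equation}
Suppose that $b$ is good for $F$, and let $x\in F_1$, $y\in F_2$ and $w\in R^m$. The pairs $(xw^\T,0)$ and $(0,wy^\T)$ lie in $\mathcal E(F)$. As $w$ is arbitrary, \eqref{eq:good} yields
$$\sum_iA_ib_i^\T x=0\qquad\text{and}\qquad\sum_iA_i^\T(b_i-c_i)y=0.$$
Therefore the formula
$$\iota_b(x,y,u,v,z)=\big(x,\ y,\ u+((b_i-c_i)y)_i,\ v+(b_i^\T x)_i,\ z+b(x,y)\big)$$
defines a bijection $P_0(F)\to P_1(F)$. It is a homomorphism because
$$b(x,y)+b(x',y')+(b-c)(x,y')+b(x',y)+c(x,y')=b(x+x',y+y').$$
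Note that $\iota_b$ depends only on the restriction of $\langle\,\cdot\,,b\rangle$ to $L(F)$. Let $\mathcal I(F)$ be the set of all $\iota_b$ with $b$ good for $F$.

Let $F\leq F'$ be small. A tuple that is good for $F'$ is good for $F$. Conversely, let $b$ be good for $F$. By the claim, $\partial(C,C')\mapsto\tr(C'c_1^\T)$ is a well-defined linear functional on $\partial\mathcal E(F')$. It agrees with $\langle\,\cdot\,,b\rangle$ on $\partial\mathcal E(F')\cap L(F)=\partial\mathcal E(F)$. So this functional and the restriction of $\langle\,\cdot\,,b\rangle$ to $L(F)$ have a common extension to $\partial\mathcal E(F')+L(F)$. As $R$ is self-injective, this extends to a functional $\langle\,\cdot\,,b'\rangle$ on all tuples. Then $b'$ is good for $F'$, and $\iota_{b'}$ extends $\iota_b$.

Finally, $\mathcal E(0)=0$, so every $b$ is good for the trivial subgroup. By the previous paragraph, no $\mathcal I(F)$ is empty.
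\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $m\geq1024k$ be least such that Lemma~\ref{lem:expander} applies, and put $\ell=2k$. The groups $G_0=G(P_0)$ and $G_1=G(P_1)$ are the preimages of the same subgroup $\bar G$ of $(B\wr\C_2)\times Y$, and they have the same order $2^{O(k)}$. By Proposition~\ref{prop:transfer} and Lemma~\ref{lem:twogroups}, $G_1$ is CCA and $G_0$ is not.

The rest is the usual bijective back-and-forth argument \cite{Hella}. For a tuple $\mathbf g$ of at most $k$ elements of $G_0$, let $F(\mathbf g)\leq B$ be generated by $\psi(x)$ and $\psi(x')$, for all entries $((x,x')\tau^j,y)$ of $\mathbf g$. This subgroup is small, and depends only on the image of $\mathbf g$ in $\bar G$. For small $F$, let $G_\delta(F)=G_\delta\cap\big((P_\delta(F)\wr\C_2)\times Y\big)$. Each $\iota\in\mathcal I(F)$ induces an isomorphism
$$\iota\colon G_0(F)\to G_1(F),\qquad((x,x')\tau^j,y)\mapsto((\iota x,\iota x')\tau^j,y),$$
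which commutes with the maps to $\bar G$.

Fix $k$ variables. We prove the following by induction on a formula $\phi$ in these variables. If $\mathbf g$ assigns values in $G_0$ to some of the variables, including the free ones, and $\iota\in\mathcal I(F(\mathbf g))$, then $\phi(\mathbf g)$ holds in $G_0$ if and only if $\phi(\iota\mathbf g)$ holds in $G_1$. This is clear for equations and for Boolean connectives.

Suppose that $\phi$ says that at least $j$ values of some variable satisfy $\phi'$. Delete the value of that variable from $\mathbf g$, if it has one, and restrict $\iota$ accordingly. For each $\gamma\in\bar G$, Lemma~\ref{lem:localiso} lets us extend $\iota$ to some $\iota_\gamma\in\mathcal I(F(\mathbf g,g))$, where $g$ is any element of $G_0$ over $\gamma$. The map $\iota_\gamma$ takes the fibre of $G_0$ over $\gamma$ bijectively to the fibre of $G_1$ over $\gamma$. Together, these maps of fibres form a bijection $\mu\colon G_0\to G_1$. By induction, $\phi'(\mathbf g,g)$ holds if and only if $\phi'(\iota\mathbf g,\mu(g))$ does. So $\phi'$ has equally many solutions in the two groups, which completes the induction. Taking $\mathbf g$ empty proves the theorem.
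\end{proof}

\section{CCA groups are hard to recognise}\label{sec:hard}

To prove the lower bound in Theorem~\ref{thm:hard}, we must encode a formula with about $m^2$ variables in a group of order $2^{O(m)}$. A truth assignment will be stored in the $O(m)$ generators that a flip inverts, each of which holds $O(m)$ bits. All vector spaces in this section are over $\FF_2$.

\subsection{Groups of class three}

\begin{defn}
A \emph{system} consists of vector spaces $E$, $U$ and $Z$, a map $q\colon E\to U$ whose coordinates are quadratic forms, and a bilinear map $*\colon E\times U\to Z$. Writing $\beta(x,y)=q(x+y)+q(x)+q(y)$, we require the following:
\begin{enumerate}
\item[(S1)] $x*q(x)$ is zero as a cubic polynomial in the coordinates of $x$;
\item[(S2)] the values of $\beta$ span $U$, and the values of $*$ span $Z$;
\item[(S3)] $\beta(x,E)=0$ implies $x=0$, and $E*u=0$ implies $u=0$.
\end{enumerate}
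A \emph{derivation} is a linear map $D\colon E\to U$ such that, for some linear map $D'\colon U\to Z$,
\begin{equation}\label{eq:der}
x*Dy+y*Dx=D'\beta(x,y)\qquad\text{for all $x,y\in E$}.
\end{equation}
Let $E_0$ be a subspace of $E$. A \emph{solution} for $E_0$ is a pair $(D,T)$, where $D$ is a linear map $E\to U$ and $T$ is a non-empty subset of $E_0\setminus\{0\}$, such that $Dx=q(x)$ for all $x\in T$, and $E=\ker D+\langle T\rangle$.
\end{defn}

\begin{lem}\label{lem:system}
Given a system and a subspace $E_0\leq E$, there is a marked group $P$ of order $|E||U||Z|$, computable in time polynomial in this order, with the following properties.
\begin{enumerate}
\item If $P$ has a weak flip, then there is a solution $(D,T)$ in which $D$ is a derivation.
\item Suppose that there is a solution $(D,T)$ with $D=D_0+\beta(v,\,\cdot\,)\neq0$, where $v\in E$ and $D_0$ is a linear map with $x*D_0x=0$ for all $x$. Then $P$ has a flip.
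\end{enumerate}
\end{lem}
\begin{proof}
Choose a bilinear map $\gamma\colon E\times E\to U$ with $\gamma(x,x)=q(x)$. By (S1), each coordinate of the trilinear map $x*\gamma(y,w)$ is a sum of terms of the forms $(x_iy_j+x_jy_i)w_k$ and $x_i(y_jw_k+y_kw_j)$. These are the coboundaries of $x_ix_jy_k$ and $x_iy_jy_k$, respectively. Hence there is a map $\kappa\colon E\times E\to Z$, vanishing when either argument is zero, such that
$$\kappa(x,y)+\kappa(x+y,w)+\kappa(y,w)+\kappa(x,y+w)=x*\gamma(y,w).$$
This identity says that the product
$$(x,u,z)(x',u',z')=\big(x+x',\ u+u'+\gamma(x,x'),\ z+z'+x*u'+\kappa(x,x')\big)$$
on $P=E\times U\times Z$ is associative, and it follows that $P$ is a group.

The elements with $x=0$ form an elementary abelian normal subgroup $V=U\oplus Z$. An element over $x\in E$ acts on $V$ by $(u,z)\mapsto(u,z+x*u)$. Modulo $Z$, squares and commutators are given by $q$ and $\beta$. By (S2) and (S3), we have $P'=\Phi(P)=V$ and $[P,V]=\Cen(P)=Z$. Thus $P$, with the natural map to $E/E_0$, is a marked group.

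(1) The map $\eta\colon P\to P/Z$ induces the identity on $E$, and $V/Z\cong U$ is central in $P/Z$. So there is a linear map $D\colon E\to U$ such that $\eta(g)=gZ\cdot Dx$ whenever $g$ lies over $x$. Then $D$ vanishes on the image of $X_+$ and agrees with $q$ on the image $T$ of $X_-$. Hence $(D,T)$ is a solution. If $g$ and $h$ lie over $x$ and $y$, then, in additive notation for $V$,
$$\eta'([g,h])=[\eta(g),\eta(h)]=[g,h]+x*Dy+y*Dx.$$
Therefore $\eta'-1$ maps $V$ to $Z$. Taking $y=0$ shows that it kills $[P,V]=Z$. It thus induces a map $D'\colon U\to Z$ satisfying \eqref{eq:der}.

(2) The bilinear map $x*D_0y$ is alternating, so it equals $Q(x+y)+Q(x)+Q(y)$ for some quadratic map $Q\colon E\to Z$. Then $(x,u,z)\mapsto(x,u+D_0x,z+Q(x))$ is an automorphism of $P$. Compose it with conjugation by an element over $v$. This gives an automorphism $\alpha_0$ with $\alpha_0(g)Z=gZ\cdot Dx$ whenever $g$ lies over $x$.

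Extend a basis of $\ker D$ to a basis of $E$ using elements of $T$, and lift this basis to generators $h_i$ of $P$. Then $\alpha_0(h_i)=h_i^{\pm1}z_i$ with $z_i\in Z$, where the sign is negative only for lifts of elements of $T$. Let $\zeta\colon P\to Z$ be the homomorphism with $\zeta(h_i)=z_i$ for all $i$. The endomorphism $g\mapsto\alpha_0(g)\zeta(g)$ sends $h_i$ to $h_i^{\pm1}$, so it is an automorphism. As $D\neq0$ and $T\subseteq E_0$, it is a flip.
\end{proof}

\subsection{Systems with few derivations}
A direct sum of systems is a system. Every derivation $D$ of it is the direct sum of derivations of the summands. Indeed, let $y$ lie in one summand and let $x$ range over another. Then $\beta(x,y)=0$, and \eqref{eq:der} and (S3) show that $Dy$ has no component in the second summand.

For $n\geq3$ and $x,p\in\FF_2^n$, put
$$x\wedge p=(x_ip_{i+1}+x_{i+1}p_i)_{i\in\ZZ/n\ZZ}.$$
Note that $x\wedge x$ is zero as a polynomial, and that $p=0$ if $x\wedge p=0$ for all $x$.

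\begin{lem}\label{lem:wedge}
If $L$ is an endomorphism of $\FF_2^n$ with $x\wedge Ly=y\wedge Lx$ for all $x$ and $y$, then $L$ is a scalar.
\end{lem}
\begin{proof}
If $y_i=y_{i+1}=0$, then the $i$th coordinate of the identity gives $(Ly)_i=(Ly)_{i+1}=0$. So the linear form $(Ly)_i$ lies in both $\langle y_i,y_{i+1}\rangle$ and $\langle y_{i-1},y_i\rangle$. As $n\geq3$, it equals $\lambda_iy_i$ for some scalar $\lambda_i$. The $i$th coordinate of the identity now gives $\lambda_i=\lambda_{i+1}$.
\end{proof}

Define a system $\mathcal T_n$ as follows. Take $E=\FF_2^3\oplus\FF_2^n$, let $U$ be the space of $3\times n$ matrices, and put $q(a,b)=ab^\T$. Let $(a,b)*p$ be the list of the products $a\wedge p'$ for the columns $p'$ of $p$, and $b\wedge p''$ for the rows $p''$ of $p$. Let $Z$ be the span of these lists, so that $\dim Z\leq6n$. Conditions (S1)--(S3) are immediate.

The map $\beta$ vanishes on each of the two summands of $E$. Applying \eqref{eq:der} and Lemma~\ref{lem:wedge} to each column and each row, we see that every derivation of $\mathcal T_n$ has the form
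\begin{equation}\label{eq:rigid}
D(a,b)=ab_0^\T+a_0b^\T\qquad\text{for some $a_0\in\FF_2^3$ and $b_0\in\FF_2^n$}.
\end{equation}

\subsection{Encoding a formula}
If ETH holds, then satisfiability of $3$-CNF formulas with $N$ clauses cannot be decided in time $2^{o(N)}$ \cite{IPZ}. Tovey's reduction \cite{Tovey} increases the size only by a constant factor. So we may assume that each clause involves three distinct variables, and that each variable occurs in at most four clauses.

Fix such a formula, with at most $m^2$ variables and clauses in total. Consider the bipartite graph joining each clause to its variables. We distribute the variables among $30m$ boxes and the clauses among $30m$ further boxes, so that no box has more than $m$ members and at most one edge joins any two boxes. (A similar grouping is used in \cite{Cygan}.) To do this, place the vertices one at a time. When placing a vertex, avoid
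\begin{itemize}
\item the boxes that are full (at most $m$),
\item the boxes containing a vertex at distance two from it (at most $12$), and
\item the boxes already joined to the box of one of its neighbours (at most $16m$).
\end{itemize}
Index the variable boxes by $I_V$ and the clause boxes by $I_C$, where $I=\{0,1,\dots,60m\}$ is the disjoint union of $\{0\}$, $I_V$ and $I_C$. Number the members of each box.

Let $\Xi$ be the vector space with coordinates $e_i$ ($i\in I$), $p_s$, $l_{sh}$ and $t_{sh}$ ($1\leq s\leq m$, $1\leq h\leq3$). Let $\sigma$, $\sigma_V$ and $\sigma_C$ be the sums of the $e_i$ over $I$, $I_V$ and $I_C$, respectively. Call $\xi\in\Xi$ \emph{admissible} if it satisfies
\begin{equation}\label{eq:adm}
\begin{gathered}
e_i\sum_{j<i}e_j=0,\qquad p_s(p_s+\sigma_V)=0,\qquad l_{sh}(l_{sh}+\sigma_C)=0,\\
t_{sh}(t_{sh}+l_{sh})=0,\qquad(t_{s1}+t_{s2}+t_{s3}+\sigma_C)^2=0
\end{gathered}
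\end{equation}
for all $i$, $s$ and $h$. These are $O(m)$ equations, each saying that a product of two linear forms vanishes.

If $\xi$ is admissible and non-zero, then $e(\xi)=(e_i(\xi))_{i\in I}$ is a standard basis vector $\one_i$, and we call $i$ the \emph{type} of $\xi$. If $i=0$, all other coordinates vanish. If $i\in I_V$, then $l=t=0$ and $p$ is arbitrary; we read $p_s$ as the value of the $s$th variable in box $i$. If $i\in I_C$, then $p=0$, and the possible $l$ are exactly those in which every triple $(l_{s1},l_{s2},l_{s3})$ is non-zero; we read $l_{sh}$ as the value of the $h$th literal of the $s$th clause in box $i$.

Define a symmetric $I\times I$ matrix $M(\xi)$, depending linearly on $\xi$, as follows. Suppose that the $s$th variable in box $i$ occurs in the $h$th literal of the $s'$th clause in box $j$. Then
$$M(\xi)_{ij}=M(\xi)_{ji}=\begin{cases}p_s+l_{s'h}&\text{if the literal is positive},\\ p_s+l_{s'h}+\sigma_C&\text{if it is negated}.\end{cases}$$
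All other entries are zero, including those on the diagonal and those in row and column $0$. From the description of admissible vectors, the formula is satisfiable if and only if there are admissible vectors $\xi_i$ of type $i$, for all $i\in I$, such that
\begin{equation}\label{eq:consistent}
M(\xi_i)_{ij}=M(\xi_j)_{ij}\qquad\text{for all $i,j\in I$}.
\end{equation}

Let $\mathcal M$ be the space spanned by $M(\Xi)$ and the matrices $N_k=\one_0\one_k^\T+\one_k\one_0^\T$ for $k\in I\setminus\{0\}$. It has dimension $O(m)$. We enlarge $\mathcal T_{|I|}$ to the \emph{main system}, which is defined on $\FF_2^3\oplus\FF_2^I\oplus\mathcal M$ by
$$q(a,e,M)=(ae^\T,\ Me),\qquad(a,e,M)*(p,u)=\big((a,e)*p,\ e^\T u\big).$$
Here $p$ is a $3\times|I|$ matrix, $u\in\FF_2^I$, and $Z$ is again the span of the values of $*$. Condition (S1) holds because each $M\in\mathcal M$ is symmetric with zero diagonal. The matrices $N_k$ ensure (S2), and (S3) is clear.

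Form the direct sum of the main system with one copy of $\mathcal T_3$ for each equation in \eqref{eq:adm}, and let $E$, $U$ and $Z$ now denote the spaces of this sum. They have dimension $O(m)$. Put $\mathbf a=(1,0,0)^\T$. Define a linear map $\xi\mapsto\hat\xi$ from $\Xi$ to $E$ by giving $\hat\xi$ the component
$$(\sigma(\xi)\mathbf a,\ e(\xi),\ M(\xi))$$
in the main system, and the component $(\lambda(\xi)\mathbf a,\lambda'(\xi)\mathbf a)$ in the copy of $\mathcal T_3$ belonging to the equation $\lambda\lambda'=0$. Let $E_0$ be the image of this map, and let $P$ be the marked group given by Lemma~\ref{lem:system}.

\begin{prop}\label{prop:sat}
The group $G(P)$ is non-CCA if and only if the formula is satisfiable.
\end{prop}
\begin{proof}
Let $H$ be the subspace of $E$ on which the coordinate $e$ of the main component is zero.

Suppose that the formula is satisfiable, and take $\xi_i$ as in \eqref{eq:consistent}. The matrix $X$ whose $i$th column is $M(\xi_i)\one_i$ is symmetric with zero diagonal. Define $D$ to be zero on the copies of $\mathcal T_3$, and by
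$$D(a,e,M)=(\mathbf ae^\T,\ Xe)$$
on the main system. Then $D$ agrees with $q$ on $T=\{\hat\xi_i\mid i\in I\}$, and $\ker D=H$. So $(D,T)$ is a solution. Moreover $D=D_0+\beta(v,\,\cdot\,)$, where $v=(\mathbf a,0,0)$ and $D_0(a,e,M)=(0,Xe)$. As $e^\T Xe=0$ for all $e$, Lemma~\ref{lem:system}(2) gives a flip. By Proposition~\ref{prop:transfer}, $G(P)$ is non-CCA.

Conversely, suppose that $G(P)$ is non-CCA. By Proposition~\ref{prop:transfer} and Lemma~\ref{lem:system}(1), there is a solution $(D,T)$ in which $D$ is a derivation. Thus $D$ respects the direct sum, and $D(E)$ is spanned by $q(T)$.

On each copy of $\mathcal T_3$, the image of $D$ therefore lies in $\langle\mathbf a\mathbf a^\T\rangle$. By \eqref{eq:rigid}, this forces $D$ to vanish on that copy. Since $D=q$ on $T$, every $\xi$ with $\hat\xi\in T$ is admissible. It is also non-zero, and so has a type.

On the main system, write $D=(D_1,D_2)$, where $D_1$ is matrix-valued and $D_2$ is vector-valued. We apply \eqref{eq:der} to several kinds of pairs.
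\begin{itemize}
\item Pairs $(a,0,0)$, $(0,0,M)$ give $D_1(0,0,M)=0$.
\item Pairs $(a,0,0)$, $(a',0,0)$ and pairs $(0,e,0)$, $(0,e',0)$ then give $D_1(a,e,M)=ab_0^\T+a_0e^\T$, as in \eqref{eq:rigid}.
\item For pairs $(0,e,0)$, $(0,e',0)$, the last coordinate gives $D_2(0,e,0)=Xe$ with $X$ symmetric.
\item Let $v\in\FF_2^I$ be such that the last coordinate of $D'(0,u)$ is $v^\T u$. For pairs $(0,e,0)$, $(0,0,M)$, the last coordinate gives $e^\T D_2(0,0,M)=v^\T Me$. Hence $D_2(0,0,M)=Mv$.
\end{itemize}
The image of $D_1$ is spanned by the matrices $\mathbf a\one_i^\T$, where $i$ runs over the types of the vectors $\xi$ with $\hat\xi\in T$. It follows that $b_0=0$ and, since $T$ is non-empty, that $a_0=\mathbf a$. So this image has dimension $|I|$. Hence, for every $i\in I$, there is an admissible $\xi_i$ of type $i$ with $\hat\xi_i\in T$.

It also follows that $\ker D\leq H$. Since $E=\ker D+E_0$, we get $H=\ker D+(H\cap E_0)$. Every element of $H\cap E_0$ has main component $(0,0,M)$ with $M\in M(\Xi)$, and so
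$$D_2(H)\subseteq M(\Xi)v.$$
The vectors in $M(\Xi)v$ are zero in position $0$, whereas $D_2(0,0,N_k)=N_kv$ has entry $v_k$ there. Hence $v_k=0$ for all $k\neq0$. This gives $M(\Xi)v=0$, and so $D_2(H)=0$. Therefore $D_2(a,e,M)=Xe$.

The equation $D\hat\xi_i=q(\hat\xi_i)$ now gives $X\one_i=M(\xi_i)\one_i$ for all $i$. As $X$ is symmetric, \eqref{eq:consistent} holds, and the formula is satisfiable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Given a formula as above with $N$ clauses, we may take $m=O(\sqrt N)$. The $2$-group $G(P)$ has order $2^{O(m)}$, and its multiplication table can be written down in time $2^{O(m)}$. By Proposition~\ref{prop:sat}, an algorithm recognising CCA $2$-groups in time $n^{o(\log n)}$ would decide satisfiability in time $2^{o(m^2)}=2^{o(N)}$, contrary to ETH.

For the upper bound, let $|G|=n$. As in Lemma~\ref{lem:quadratic}, it suffices to test minimal generating sets $S=\{s_1,\dots,s_r\}$. These have $r\leq\log n$, so they can be listed in time $n^{\log n+O(1)}$. For each one, form the graph on $G\times\{1,\dots,r\}$ in which the vertex $(x,i)$ has colour $i$ and is joined to $(xs_i^{\pm1},i)$ and to $(x,i\pm1)$, where these exist. This graph has valency at most four, and its automorphism group is $\Aut_c(\Cay(G,S))$. Generators for the automorphism group of a vertex-coloured graph of bounded valency can be found in polynomial time \cite{Luks}. It only remains to test whether each generator is affine, which also takes polynomial time.
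\end{proof}

\end{document}
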